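\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\III}{\mathcal{I}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Boundedness uniformly in the dimension]{Boundedness of K-semistable Fano manifolds of large degree, uniformly in the dimension}
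\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study K-semistable Fano manifolds whose anti-canonical degree exceeds an arbitrary fixed fraction of that of projective space. In large dimension, such a manifold is a weighted complete intersection from one of finitely many series, unless its rational curves of bounded degree sweep out a subvariety of bounded codimension. The same dichotomy holds for compact K\"ahler manifolds with Ricci curvature and volume bounded from below in the corresponding way.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are defined over $\bC$. A {\it Fano manifold} is a smooth projective variety $X$ with $-K_X$ ample. The {\it degree} of a curve on $X$ means its anti-canonical degree, and $B_e(X)$ denotes the closed subset swept out by the rational curves of degree at most $e$.

Jiang \cite{Jia20} proved that K-semistable $\bQ$-Fano varieties of dimension $n$ are bounded once $(-K_X)^n$ is bounded from below. Like the boundedness of Fano manifolds \cite{KMM92}, this is a statement about one dimension at a time, and it does not say what the varieties are. There is, however, a natural way to impose a lower bound on the degree in all dimensions at once. By Fujita \cite{Fuj18}, a K-semistable Fano manifold satisfies $(-K_X)^n\leq (n+1)^n$, with equality only for $\bP^n$. So one can fix $\theta>0$ and ask for the manifolds with $(-K_X)^n>\theta(n+1)^n$.

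The answer is known near the top of the range. Li and Miao \cite{LM25} showed that the second largest degree is $2n^n$, attained exactly by the quadric and by $\bP^1\times\bP^{n-1}$. This corresponds to $\theta\approx 2/e$. Zhang \cite{Zha22} and Li, Miao, and Zhang \cite{LMZ26} extended these two bounds to K\"ahler manifolds of positive Ricci curvature. We treat every $\theta>0$, and show that the two examples of Li and Miao represent the only two kinds of behaviour.

We call $X$ a {\it weighted complete intersection of complexity at most $N$} if $\Pic X=\bZ H$ with $H$ ample, and $\bigoplus_k H^0(X,kH)$ is the quotient of a weighted polynomial ring by a homogeneous regular sequence, where there are at most $N$ equations, at most $N$ variables of degree greater than $1$, and all degrees are at most $N$. If one disregards the number of variables of degree $1$, these manifolds fall into finitely many series.

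\begin{thm}\label{main}
Fix $0<\theta<1$ and put $c=\lceil 30000/\theta^2\rceil$. There is an integer $N$ depending only on $\theta$ such that every K-semistable Fano manifold $X$ of dimension $n\geq N$ with $(-K_X)^n>\theta(n+1)^n$ satisfies exactly one of the following:
\begin{enumerate}
\item the rational curves of degree at most $c$ sweep out a subset of codimension at most $c$;
\item $X$ is a weighted complete intersection of complexity at most $N$ and Fano index at least $n+1-c$.
\end{enumerate}
\end{thm}

Nothing is assumed about the Picard number or the index. In particular, the line bundle $H$ in (2), which is roughly an $n$-th root of $-K_X$, has to be produced in the proof. Case (1) cannot be omitted, and the order $\theta^{-2}$ of $c$ is optimal, by Example \ref{ex}(2).

Theorem \ref{main} gives a counterpart, across all dimensions, of the discreteness of degrees in \cite[Corollary 1.2]{Jia20}. Recall that the {\it pseudo-index} is the least degree of a rational curve.

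\begin{cor}\label{cor}
Fix $\theta$ and $c$ as above. Consider the K-semistable Fano manifolds of all dimensions $n$ with $(-K_X)^n>\theta(n+1)^n$ and pseudo-index greater than $c$. Apart from finitely many deformation families, they are weighted complete intersections from finitely many series. The ratios $(-K_X)^n/(n+1)^n$ have finitely many accumulation points, all of the form $v\exp(-k)$ with $v,k\in\bZ$.
\end{cor}

In \cite{Jia20}, K-semistability enters only through the alpha-invariant. Here we need the finer stability threshold $\delta(L)$, recalled in Section \ref{sec delta}. As $X$ is K-semistable exactly when $\delta(-K_X)\geq 1$, Theorem \ref{main} is the case $L=-K_X$ of the next statement.

\begin{thm}\label{general}
The conclusion of Theorem \ref{main} holds for every Fano manifold $X$ of dimension $n\geq N$ carrying an ample $\bQ$-divisor $L$ such that $-K_X-L$ is nef, $\delta(L)\geq 1$, and $L^n>\theta(n+1)^n$.
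\end{thm}

\begin{example}\label{ex}
Both cases occur.
\begin{enumerate}
\item The Fermat hypersurface of degree $d\leq n+1$ in $\bP^{n+1}$ is K\"ahler--Einstein \cite{Tia00}. Its ratio $(-K_X)^n/(n+1)^n$ tends to $d\exp(1-d)$ as $n\to\infty$. So infinitely many series appear as $\theta\to 0$.
\item For $n\geq 2k$, the K\"ahler--Einstein manifold $\bP^k\times\bP^{n-k}$ has pseudo-index $k+1$ and does not satisfy (2). Its ratio tends to $(k+1)^k\exp(-k)/k!$, which has order $k^{-1/2}$.
\end{enumerate}
\end{example}

Stability is used only once, in an inequality bounding $L^n$ in terms of the splitting type of $T_X$ on a free rational curve, see Lemma \ref{volume}. It plays the role of \cite[Lemma 3.1]{Jia20}, but loses only an absolute constant. It implies that the least degree of a free rational curve is close either to $0$ or to $n$. This reduces Theorem \ref{general} to the following.

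\begin{thm}\label{curves}
Fix an integer $c\geq 0$. Let $X$ be a Fano manifold of dimension $n\geq 2c+2$. Assume that every free rational curve has degree at least $n+1-c$ and that $\codim B_{c+1}(X)\geq c+3$. Then $X$ has Picard number one, and its index is the least degree of a free rational curve. Moreover, there is an integer $N$ depending only on $c$ such that, if $n\geq N$, then $X$ is a weighted complete intersection of complexity at most $N$.
\end{thm}

Theorem \ref{general} also has a differential-geometric form, in which the metric need not be Einstein.

\begin{thm}\label{ricci}
The conclusion of Theorem \ref{main} holds for every compact K\"ahler manifold $(X,\omega)$ of dimension $n\geq N$ with $\mathrm{Ric}(\omega)\geq\omega$ and $\int_X\omega^n>\theta(2\pi)^n(n+1)^n$.
\end{thm}

\begin{remark}
We do not classify the manifolds in case (1), and we do not know whether this case occurs with Picard number one. Singular varieties are not treated. The proof uses two recent results, quoted as Theorems \ref{ihc} and \ref{fujita}.
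\end{remark}

\begin{remark}
Covering rational curves also answer the question in \cite[Remark 1.7]{Jia20}. A $\bQ$-Fano variety of dimension $n\geq2$ is covered by rational curves of degree at most $2n$ \cite{MM86}, so the case $k=1$ of \cite[Lemma 3.1]{Jia20} gives
$$\alpha(X)^{n-1}(-K_X)^n\leq 2n^2(n-1)^{n-1}.$$
Fix $s>n-1$. If $\alpha(X)\leq 1$ and $\alpha(X)^s(-K_X)^n>\theta$, then both $\alpha(X)$ and $(-K_X)^n$ are bounded from below, and \cite[Theorem 1.3]{Jia20} applies. The varieties with $\alpha(X)>1$ are bounded by \cite{Bir19}. Thus, in fixed dimension, $\alpha(X)^s(-K_X)^n>\theta$ implies boundedness for every $s>n-1$. Jiang showed that this fails for $s\leq n-1$.
\end{remark}

\section{Preliminaries}
\subsection{Notation and conventions}
We write $x_+=\max\{x,0\}$. The empty set has infinite codimension. The {\it index} of a Fano manifold is the largest integer dividing $-K_X$ in $\Pic X$. The Hilbert series of a graded ring $R$ is denoted by $H_R(t)$.

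\subsection{Volumes and stability thresholds}\label{sec delta}
Let $L$ be an ample $\bQ$-divisor on a projective manifold $X$ of dimension $n$. Let $v$ be a divisorial valuation, that is, a positive multiple of $\ord_E$ for a prime divisor $E$ over $X$, and let $A(v)$ be its log discrepancy. Put
$$\vol(L;v\geq t)=\lim_{m}\frac{n!}{m^n}\dim\{s\in H^0(X,mL)\mid v(s)\geq mt\},$$
where $m$ is sufficiently divisible, and
$$S(v)=\frac1{L^n}\int_0^\infty\vol(L;v\geq t)\,dt,\qquad \delta(L)=\inf_v\frac{A(v)}{S(v)}.$$
A Fano manifold is K-semistable if and only if $\delta(-K_X)\geq1$, see \cite{BJ20}. If $2\pi c_1(L)$ contains a K\"ahler form with $\mathrm{Ric}(\omega)\geq\omega$, then $\delta(L)\geq 1$, see \cite{BBJ21, Zha22}. A monomial valuation at a point with positive rational weights $w_i$ is divisorial and has log discrepancy $\sum w_i$.

\subsection{Rational curves}
A non-constant map $f:\bP^1\to X$ is {\it free} if $f^*T_X$ is nef. The following facts about a Fano manifold of dimension $n$ can be found in \cite[II.3, II.7, IV.2, IV.3]{Kol96}.
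\begin{itemize}
\item[(R1)] Free maps of degree $d$ form a smooth open subset of $\Hom(\bP^1,X)$ of dimension $d+n$, on which evaluation at any point of $\bP^1$ is smooth. Those meeting a closed subset of codimension $b$ form a set of dimension at most $d+n+1-b$.
\item[(R2)] For each $d$ there is a dense open subset of $X$ such that all rational curves of degree at most $d$ meeting it are free.
\item[(R3)] If $\ell$ is the least degree of a free map, a general free map of degree $\ell$ has
$f^*T_X\simeq\OO(2)\oplus\OO(1)^{\ell-2}\oplus\OO^{n+1-\ell}$.
\item[(R4)] Two free curves can be deformed so as to meet. Their union is then a smooth point of the space of stable maps, and it deforms to a free curve.
\item[(R5)] Any rational curve, after suitable free curves are attached to it, deforms to a free curve.
\end{itemize}

The next theorem is a consequence of the integral Hodge conjecture for one-cycles on rationally connected manifolds, which was proved recently, together with \cite{TZ14}.

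\begin{thm}[\cite{HW26, IHC26}]\label{ihc}
If $X$ is a rationally connected projective manifold, then $H_2(X,\bZ)$ is generated by classes of rational curves. In particular, if $\Pic X=\bZ H$, then the $H$-degrees of rational curves have greatest common divisor $1$.
\end{thm}

\subsection{Fujita's freeness conjecture}
\begin{thm}[\cite{OAI26a}]\label{fujita}
If $H$ is an ample line bundle on a projective manifold $X$ of dimension $n$, then $K_X+(n+1)H$ is globally generated.
\end{thm}

\subsection{Two anti-concentration estimates}
\begin{itemize}
\item[(P1)] A log-concave probability density on $\bR$ of variance $\sigma^2$ is at most $1/\sigma$ \cite[Lemma 5.5]{LV07}. This applies to non-zero linear combinations of independent exponential variables.
\item[(P2)] Fix $\lambda,\epsilon>0$. Suppose that each of $n$ independent random variables lies in any given interval of length $\lambda$ with probability at most $1-\epsilon$. Then their sum lies in any given unit interval with probability at most $C(\lambda,\epsilon)/\sqrt n$. This is the Kolmogorov--Rogozin inequality \cite{Rog61}.
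\end{itemize}

\subsection{Ananyan and Hochster's results}
\begin{thm}[{\cite[Theorem D]{AH20}}]\label{AH}
Let $I$ be an ideal generated by at most $m$ forms of degree at most $d$ in a standard graded polynomial ring. The following are bounded in terms of $m$ and $d$, independently of the number of variables: the length, ranks, and shifts of the minimal free resolution of $I$; and the number and degrees of the minimal generators of each minimal prime of $I$.
\end{thm}

We need a consequence for weighted rings. For explicit bounds of this type in the standard graded case, see \cite{CDS}.

\begin{lem}\label{prime}
Let $\mathfrak p$ be a homogeneous prime of height at most $h$ in a positively graded polynomial ring $S$, and let $d\geq1$. The coefficients of $H_{S/\mathfrak p}(t)/H_S(t)$ in degrees at most $d$ are bounded in terms of $h$ and $d$. If $\mathfrak p$ is generated in degrees at most $d$, then its total Betti number is bounded in terms of $h$ and $d$.
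\end{lem}
\begin{proof}
Replace each variable of degree $w\geq2$ by $u_1v_1^{w-1}+u_2v_2^{w-1}$, using four new variables of degree $1$. This is a faithfully flat graded extension with geometrically integral fibers. It preserves primality, height, and graded Betti numbers. So we may assume that $S$ is standard graded.

Put $\mathfrak q_0=0$. If $\mathfrak p$ contains a form $F\notin\mathfrak q_i$ of degree at most $d$, let $\mathfrak q_{i+1}\subset\mathfrak p$ be a minimal prime of $\mathfrak q_i+(F)$. After at most $h$ steps we reach a prime $\mathfrak q$ which agrees with $\mathfrak p$ in degrees at most $d$. Applying Theorem \ref{AH} at each step, we see that the minimal free resolution of $\mathfrak q$ is bounded in terms of $h$ and $d$. Both assertions follow.
\end{proof}

\section{Proof of the theorems}
The proof has three parts. We first use stability to locate the least degree of a free curve. We then show that all rational curves are multiples of a single one, which gives the root of $-K_X$. Finally we determine the section ring of this root.

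The idea of testing stability by a weighted valuation attached to a rational curve is due to Li and Miao \cite{LM25}. In the version below we work along the graph of the curve, so its singularities play no role.

\begin{lem}\label{volume}
Let $X$ be a Fano manifold of dimension $n$, and $L$ an ample $\bQ$-divisor with $-K_X-L$ nef and $\delta(L)\geq1$. Let $f$ be a free map with $f^*T_X\simeq\bigoplus\OO(a_i)$, where $a_1\geq\dots\geq a_n\geq0$. If exactly $q\geq1$ of the $a_i$ vanish, then
$$L^n\leq 61\,n^n\,a_1\sqrt{\frac{n}{q\sum a_i^2}}.$$
\end{lem}
\begin{proof}
Put $b_i=a_i/(3a_1)$, $w_i=1-b_i\in[2/3,1]$, and $\beta=\sum b_i$. Then $\deg f^*L\leq\sum a_i=3a_1\beta$.

Let $\III$ be the ideal of the graph of $f$ in $\bP^1\times X$, so that $\III/\III^2\simeq\bigoplus\OO(-a_i)$. Choose local generators $z_1,\dots,z_n$ of $\III$ lifting frames of the summands. Let $\III_s$ be generated by the monomials $z^k$ with $w\cdot k\geq s$. Another choice changes $z_i$ by a unit and an element of $\III^2\subset\III_{4/3}$. Since $w_i<4/3$, the ideals $\III_s$ are globally defined, and the associated graded sheaf is $\bigoplus_k\OO(-a\cdot k)$. On $\{0\}\times X$ they restrict to the valuation ideals of a monomial valuation $v$ at $f(0)$, with $A(v)=n-\beta$.

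Fix $t>0$ and a sufficiently divisible $m$. Let $\mathcal J$ be the direct image on $\bP^1$ of $\mathrm{pr}_2^*\OO_X(mL)\otimes\OO/\III_{mt}$. It is a vector bundle, filtered by line bundles of degrees $m\deg f^*L-a\cdot k$ with $w\cdot k<mt$. Let $\mathcal Q$ be the image of $H^0(X,mL)\otimes\OO_{\bP^1}\to\mathcal J$. As $\mathcal Q$ is globally generated,
$$(3a_1m+1)\rank\mathcal Q\leq h^0(\mathcal Q(3a_1m))\leq\sum_{w\cdot k<mt}\big(3a_1m(1+\beta)-a\cdot k+1\big)_+.$$
Looking at the fiber over $0$, we see that $v(s)\geq mt$ imposes at most $\rank\mathcal Q$ conditions on $H^0(X,mL)$. Letting $m\to\infty$ gives
$$\vol(L;v\geq t)\geq L^n-n!\int_{k\in\bR^n_{\geq0},\ w\cdot k\leq t}(1+\beta-b\cdot k)_+\,dk.$$
Integrate over $0\leq t\leq A(v)+1$ and use $S(v)\leq A(v)$. We obtain
$$L^n\leq n!\int_{\bR^n_{\geq0}}x_+y_+\,dk,\qquad x=n-\beta+1-w\cdot k,\quad y=1+\beta-b\cdot k.$$

Note that $x+y=n+2-\sum k_i$. Regard the $k_i$ as independent exponential variables of mean $1$, and put $\gamma(x)=x_+e^{-x}$, which has integral $1$. The last inequality reads
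$$L^n\leq n!\,e^{n+2}\,\bE[\gamma(x)\gamma(y)].$$
The $q$ variables with $a_i=0$ do not occur in $y$, and occur in $x$ with coefficient $-1$. Integrating them first and applying (P1) twice,
$$\bE[\gamma(x)\gamma(y)]\leq\frac{\bE[\gamma(y)]}{\sqrt q}\leq\frac{1}{\sqrt{q\sum b_i^2}}=\frac{3a_1}{\sqrt{q\sum a_i^2}}.$$
We conclude by $n!\,e^n\leq e\,n^{n+1/2}$ and $3e^3<61$.
\end{proof}

The second part is a form of Mori's bend and break. Breaking conics into two lines goes back to Miyaoka's characterization of quadrics \cite{Miy04}, and a similar dimension count for polynomial curves appears in \cite{OAI26b}.

\begin{prop}\label{index}
Let $X$ and $c$ be as in Theorem \ref{curves}, and let $\ell$ be the least degree of a free rational curve. Then $\Pic X=\bZ H$ and $-K_X=\ell H$.
\end{prop}
\begin{proof}
Put $B=B_{c+1}(X)$. The assumptions give
\begin{equation}\label{numerics}
2\ell\geq n+4,\qquad n+2-\ell\leq c+1<\ell.
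\end{equation}

{\it Step 1. A space of polynomial curves.} Embed $X$ by $|-aK_X|$ for some $a>0$, with coordinates $x_0,\dots,x_r$. Let $M$ be an irreducible component of the space of free maps, say of degree $d$. By (R2), choose a dense open set $U\subset\{x_0\neq0\}$ such that every rational curve of degree at most $d$ meeting $U$ is free. Then $U\cap B=\emptyset$.

A map $g:\bP^1\to X$ with $g(\infty)\in U$ is represented by a unique tuple $\hat g$ of polynomials in $t$ without common zero whose $0$-th entry is monic. Consider the space of pairs $(F,y)$, where $y\in U$ and $F=(F_0,\dots,F_r)$ is a tuple of polynomials of degree at most $ad$, such that $F_0$ is monic of degree $ad$ and the coefficients of $t^{ad}$ define a point of $U$. Let $Z$ be the closure in this space of
$$\{(\hat f,f(0))\mid f\in M,\ f(0),f(\infty)\in U\}.$$
It is irreducible of dimension $d+n$. The action $F(t)\mapsto s^{ad}F(t/s)$ of $\bC^*$ on $Z$ extends to $s=0$. Hence
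$$D=\{F_0(0)=0\}\subset Z$$
is non-empty, of pure dimension $d+n-1$.

At a point $(F,y)\in Z$, write $F=P\hat g$ with $P$ monic. The map $g$ is free or constant. Approach the point along a curve whose general member comes from $M$, and take the stable limit of the graphs in $\bP^1\times X$. It consists of the graph of $g$ together with, for each root $p$ of $P$, a tree of rational curves through $g(p)$ of degree $\ord_p(P)/a$. Let $m=d-\deg g$ be the total degree of the trees.

On $Z$ we have $F(0)=F_0(0)y$, where $y$ is normalized by $y_0=1$. So at a point of $D$ we have $P(0)=0$, and the tree over $0$ passes through $y$.

{\it Step 2. The boundary in codimension one.} Let $D^*\subset D$ be the constructible set where $P=t^{am}$, $m\leq n+2$, and $g$ does not meet $B$. We claim that
\begin{equation}\label{small}
\dim(D\setminus D^*)\leq d+n-3.
\end{equation}
Let $u$ be the number of roots $p\neq0$ of $P$ with $g(p)\in U$. The trees over these roots and over $0$ meet $U$, so $m\geq(u+1)\ell$. The remaining roots lie in the finite set $g^{-1}(X\setminus U)$. Counting parameters for $g$, for the roots, and for $y$, we see that the points of $D$ with given $m$ and $u$ form a set of dimension at most
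$$(d-m+n)+u+n.$$
This is at most $d+n-3$ if $u\geq1$, by \eqref{numerics}, and also if $u=0$ and $m\geq n+3$. If $u=0$ and $g$ meets $B$, then (R1) lowers the bound by $c+2$, to at most $d-\ell+2n-c-2\leq d+n-3$.

In the remaining case $m\leq n+2$ and $g$ misses $B$. A tree over a root $p\neq0$ would have degree at most $n+2-\ell\leq c+1$, forcing $g(p)\in B$. So $P=t^{am}$, and \eqref{small} follows.

{\it Step 3. Breaking off a free curve.} Take a general point of a component of $D$. It lies in $D^*$. Its tree has a non-constant component $T$ through $y$, which is free, say of degree $m_0\geq\ell$. The other non-constant components have degree at most $c+1$, so they lie in $B$. Since $g(0)\notin B$, the curve $T$ passes through $g(0)$.

Pairs of points joined by a free curve of degree $m_0$ form a set of dimension at most $m_0+n-1$. By (R1), the maps $g$ with given $g(0)$ depend on $d-m$ parameters. Thus
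$$d+n-1\leq(m_0+n-1)+(d-m),$$
and so $m_0=m$. Therefore the numerical class of $M$ is $[g]+[T]$. By induction on $d$, every free curve is numerically a sum of free curves of degree at most $n+2$.

{\it Step 4. The class $[g]$ is constant on $D^*$.} Let $D_i$ be a component of $D$, with general point given by $t^{am}\hat g$, and let $t^{am'}\hat g'$ give any point of $D_i\cap D^*$. Then $t^{a(m'-m)}\hat g'$ is a limit of the tuples $\hat g$. If $m'>m$, there is a tree of degree $m'-m\leq n+2-\ell\leq c+1$ through $g'(0)$, contrary to $g'(0)\notin B$. So $m'=m$ and $g'$ is a deformation of $g$. Hence $[g]$ is constant on $D_i\cap D^*$.

By \eqref{small}, it now suffices to join any two components of $D$ by a chain of components whose consecutive intersections have dimension at least $d+n-2$. It is enough to do this for the preimage $D^\nu$ of $D$ in the normalization $Z^\nu$. The completed local rings of $Z^\nu$ are domains, and $D^\nu$ is cut out by one function. By Grothendieck's connectedness theorem \cite[XIII, Th\'eor\`eme 2.1]{SGA2}, such a chain exists for any two components having a common point.

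The action of Step 1 lifts to $Z^\nu$, including $s=0$. The image of the map $s=0$ is an irreducible subset of $D^\nu$, so it lies in one component. Every component of $D^\nu$ is closed and $\bC^*$-stable, so it meets this image. This gives the required chains.

{\it Step 5. Conclusion.} Let $T_1,T_2$ be free curves of degrees $d_1,d_2\leq n+2$. By (R1) and (R4) we may assume that they meet each other, miss $B$, and meet the open set $U$ chosen for $d=d_1+d_2$. By (R4), their union deforms to free curves in a unique component $M$.

Parametrize $T_1$ so that the node is at $0$ and $T_1(\infty)\in U$, and choose a general point $y\in T_2$. Smooth the union together with the points $1,\infty\in T_1$ and $y$, and give these three points the coordinates $1,\infty,0$. This shows that $(t^{ad_2}\hat T_1,y)\in D^*$. The same holds with the two curves exchanged. By Step 4, $[T_1]=[T_2]$.

By Step 3 and (R5), every rational curve is therefore numerically an integral multiple of a free curve $T$ of degree $\ell$. By the cone theorem, $X$ has Picard number one. So $\Pic X=\bZ H$ with $H$ ample, and Theorem \ref{ihc} gives $H\cdot T=1$.
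\end{proof}

In the third part we estimate sections by the slopes of jet bundles, as in Lyu--Zhang \cite{LZ26} and Bie--Yu \cite{BY26}. The use of Ananyan--Hochster uniformity to recognize complete intersections follows Erman, Sam, and Snowden \cite{ESS21}.

\begin{prop}\label{ring}
Fix an integer $c\geq0$. Let $X$ be a Fano manifold of dimension $n$ with $\Pic X=\bZ H$ and $-K_X=(n+1-c)H$, containing a free rational curve of $H$-degree $1$. If $n$ is large in terms of $c$, then $X$ is a weighted complete intersection of complexity bounded in terms of $c$.
\end{prop}
\begin{proof}
If $c=0$, then $X\simeq\bP^n$ by \cite{KO73}, so assume $c\geq1$. Implied constants depend only on $c$, unless another dependence is indicated. Put $\ell=n+1-c$ and $R=\bigoplus_kH^0(X,kH)$. By Kodaira vanishing, $R$ is a Cohen--Macaulay domain with $a$-invariant $-\ell$. Hence
$$H_R(t)=\frac{h(t)}{(1-t)^{n+1}},\qquad h(t)=1+h_1t+\dots+h_ct^c.$$

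{\it Step 1. Slopes.} Measure degrees of sheaves by $c_1=\deg\cdot H$. Let $\mu_1\geq\dots\geq\mu_n$ be the Harder--Narasimhan slopes of $T_X$, repeated according to rank. Their sum is $\ell$. Restricting to a general curve as in (R3) shows that a subsheaf of $T_X$ of rank $r$ has degree at most $r+1$. Thus
\begin{equation}\label{slopes}
\sum(\mu_i-1)_+\leq1,\qquad\sum(1-\mu_i)_+\leq c.
\end{equation}
The last Harder--Narasimhan quotient, say of rank $r$, has positive degree, as one sees on a general very free curve. So $\mu_n\geq\max\{1/r,1-c/r\}$. It follows that all $\mu_i$ lie in $[1/(c+1),2]$.

Filter $R_k\otimes\OO_X$ by the kernels of the maps to the jet bundles of $kH$. The $j$-th graded piece is a subsheaf of $S^j\Omega_X\otimes\OO_X(kH)$, say of rank $r_j$. In characteristic zero, the Harder--Narasimhan slopes of the latter bundle are $k-\mu\cdot\nu$, for $\nu\in\bZ^n_{\geq0}$ with $|\nu|=j$. The degree of the subsheaf is at most the sum of the $r_j$ largest of these slopes, and the degrees of all the graded pieces add up to $0$. So there is a set $E_k\subset\bZ^n_{\geq0}$, having $r_j$ elements of length $j$, such that
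\begin{equation}\label{balance}
\#E_k=\dim R_k,\qquad\sum_{\nu\in E_k}(k-\mu\cdot\nu)\geq0.
\end{equation}

{\it Step 2. We have $h_i=O(1)$.} Fix $m\in\{1,\dots,c+1\}$ and put $k=mn$, $\tau=m/(m+1)$. Let $\nu_1,\dots,\nu_n$ be independent, with $\nu_i$ taking the value $j\geq 0$ with probability $(1-\tau^{\mu_i})\tau^{j\mu_i}$. Put $x=k+1-\mu\cdot\nu$. By \eqref{balance},
$$\dim R_k\leq\sum_{\nu\in\bZ^n_{\geq0}}(k+1-\mu\cdot\nu)_+=\tau^{-k-1}\prod_i(1-\tau^{\mu_i})^{-1}\cdot\bE[x_+\tau^x].$$
The product is $O((m+1)^n)$, by \eqref{slopes} and the bounds on the $\mu_i$. Each $\mu_i\nu_i$ lies in a given interval of length $1/(2c+2)$ with probability at most $1-\tau^2$. So the expectation is $O(n^{-1/2})$ by (P2). Stirling's formula now gives $\dim R_{mn}=O\big(\binom{n+mn}{n}\big)$. That is,
$$\sum_{i=0}^ch_i\binom{n+mn-i}{n}\Big/\binom{n+mn}{n}=O(1),\qquad m=1,\dots,c+1.$$
As $n\to\infty$, the matrix of this system tends to the invertible Vandermonde matrix $\big((m/(m+1))^i\big)$. This proves the claim. In particular, $\dim R_1=n+1+h_1=n+O(1)$.

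{\it Step 3. The algebra $\bC[R_1]$ has dimension $n-O(1)$.} Put $\eta=1/(2c+2)$. By \eqref{slopes}, at most $c/\eta$ indices satisfy $\mu_i<1-\eta$. Only $O(1)$ vectors $\nu$ supported on these indices have $\mu\cdot\nu<1+\eta$. If $|\nu|\geq2$ and $\nu$ involves some other index, then $\mu\cdot\nu\geq(1-\eta)+2\eta=1+\eta$.

Apply \eqref{balance} with $k=1$. The vectors of length at most $1$ contribute at most $c+1$ to the sum. All but $O(1)$ of the other vectors contribute at most $-\eta$ each, and the exceptions contribute at most $1$ each. Hence $E_1$ has $O(1)$ elements of length at least $2$, and $r_1=n-O(1)$. Since $r_1$ is the generic rank of the differential of the map given by $|H|$, the claim follows.

{\it Step 4. Generators.} Choose minimal homogeneous generators of $R$, and let $g_k$ be the number of them in degree $k$. Thus $g_1=n+1+h_1$. We show by induction that $g_k=O_k(1)$ for $k\geq2$.

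Let $S'$ be the polynomial ring on the generators of degree at most $k$, where $k\geq1$, and let $R'=S'/\mathfrak p'$ be its image in $R$. By Step 3 and induction, the prime $\mathfrak p'$ has height $O_k(1)$. The series $H_R-H_{R'}$ is $g_{k+1}t^{k+1}$ plus higher terms. Hence $g_{k+1}$ is the coefficient of $t^{k+1}$ in
$$\frac{H_R}{H_{S'}}-\frac{H_{R'}}{H_{S'}}=h(t)(1-t)^{h_1}\prod_{j=2}^k(1-t^j)^{g_j}-\frac{H_{R'}}{H_{S'}}.$$
This coefficient is $O_k(1)$, by Step 2 and Lemma \ref{prime}.

By Theorem \ref{fujita}, $cH=K_X+(n+1)H$ is globally generated. So $R$ is finite over its subalgebra generated in degrees at most $c$, and
$$s:=\dim R/R_1R\leq g_2+\dots+g_c=O(1).$$
Take a system of parameters consisting of $n+1-s$ general elements of $R_1$ and $s$ general elements of $R_c$. Then $R$ is free over the subalgebra they generate, and the degrees of a basis are recorded by $h(t)(1+t+\dots+t^{c-1})^s$. Hence $R$ is generated in degrees $O(1)$.

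We conclude that the minimal presentation $R=S/\mathfrak p$ has $n+O(1)$ variables of degree $1$ and $O(1)$ other variables, all of degree $O(1)$. In particular, $\mathfrak p$ has height $O(1)$.

{\it Step 5. Relations.} Let $\sigma=n+O(1)$ be the sum of the degrees of the variables of $S$. As $R$ is Cohen--Macaulay, the dual of its minimal free resolution is again a minimal resolution. So the largest shift occurs in the last term, where it equals $\sigma-\ell=O(1)$. Thus $\mathfrak p$ is generated in degrees $O(1)$. By Lemma \ref{prime}, it has a minimal presentation
$$S^{b_2}\xrightarrow{\ \Phi\ }S^{b_1}\longrightarrow\mathfrak p\longrightarrow0$$
with $b_1,b_2=O(1)$.

Away from the vertex, $\Spec R$ is a $\bC^*$-bundle over $X$, hence smooth. At each such point, $\Phi$ has rank $b_1-\operatorname{ht}\mathfrak p$. Suppose this number is positive. Then the entries of $\Phi$ have the vertex as their only common zero on $\Spec R$. By Krull's theorem $n+1\leq b_1b_2$, which is false for large $n$. So $b_1=\operatorname{ht}\mathfrak p$, and $\mathfrak p$ is generated by a regular sequence.
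\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
The first assertion is Proposition \ref{index}. By (R3), the index is $n+1-k$ for some $0\leq k\leq c$. Apply Proposition \ref{ring} with $k$ in place of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We take $N>2c$, so that (1) and (2) exclude each other. Put $c'=\lfloor29768/\theta^2\rfloor$, and note that $c'+2\leq c$. Suppose that (1) fails. Then the least degree $\ell$ of a free curve is greater than $c$, and
$$\codim B_{c'+1}(X)\geq\codim B_c(X)\geq c'+3.$$

Put $q=n+1-\ell$. If $q\geq1$, apply Lemma \ref{volume} to the curve in (R3), for which $a_1=2$ and $\sum a_i^2=\ell+2$. We get
$$q(\ell+2)\leq122^2n/\theta^2.$$
Since $q+(\ell+2)>n$, the smaller factor is at most $2\cdot122^2/\theta^2=29768/\theta^2$. It cannot be $\ell+2$. Hence $q\leq c'$, which also holds if $q=0$. Theorem \ref{curves}, applied with $c'$, now gives (2) for suitable $N$.
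\end{proof}

\begin{proof}[Proof of Theorem \ref{ricci}]
The manifold $X$ is Fano, so $H^2(X,\bR)=H^{1,1}(X,\bR)$. Choose $\epsilon>0$ small, and then a much smaller closed real $(1,1)$-form $\xi$, such that $\omega'=(1-\epsilon)\omega+\xi$ lies in $2\pi c_1(L)$ for a $\bQ$-divisor $L$. We may arrange that $\omega'$ is K\"ahler, $\mathrm{Ric}(\omega')\geq\omega'$, and $L^n>\theta(n+1)^n$. Then $-K_X-L$ is nef, and $\delta(L)\geq1$ by Section \ref{sec delta}. So Theorem \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $L=-K_X$ in Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fano manifolds of dimension less than $N$ form finitely many families \cite{KMM92}. For $n\geq N$, the assumption on the pseudo-index rules out case (1) of Theorem \ref{main}. In case (2), $(-K_X)^n=v(n+1-k)^n$, where $0\leq k\leq c$ and $v=H^n$ is a positive integer not exceeding $N^N$. For each of these finitely many pairs $(v,k)$, the ratio tends to $v\exp(-k)$ as $n\to\infty$.
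\end{proof}

\end{document}
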